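\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\title{On Mader's Path Packing Theorem in Infinite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mader determined the maximum number of disjoint paths joining terminals of different colours in a finite graph. His result is a common generalisation of Menger's theorem and the Tutte--Berge formula. These two special cases were extended to infinite graphs, in their structural forms, by Aharoni and Berger and by Aharoni respectively. We prove in ZFC that the structural form of Mader's theorem holds in graphs of arbitrary cardinality. In particular, every graph has a strongly maximal system of edge-disjoint $T$-paths, as conjectured by Jo\'o.
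\end{abstract}

\section{Introduction}

A central result on packing paths is due to Mader. Let $G$ be a graph in which some vertices, the \textbf{terminals}, are coloured. A path is \textbf{good} if its ends are terminals of different colours and it contains no other terminal. A \textbf{packing} is a set of pairwise disjoint good paths.

A \textbf{barrier} consists of a set $X\subseteq V(G)$, a partition of $V(G)\setminus X$ into \textbf{parts}, and a colouring of some vertices outside $X$, called \textbf{labelled}. We require that every terminal outside $X$ is labelled with its own colour, and that every edge between distinct parts is \textbf{neutral}, i.e., its ends are labelled with the same colour. A \textbf{crossing} is a path inside a part whose ends are labelled with different colours and whose inner vertices are unlabelled. Every good path meets $X$ or contains a crossing.

A packing $\cP$ is \textbf{tight} for a barrier if one can assign to each $P\in\cP$ either a vertex of $X$ on $P$ or a crossing contained in $P$ in such a way that
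\begin{itemize}
\item every vertex of $X$ is assigned, and
\item each part has at most one labelled vertex that is not an end of an assigned crossing.
\end{itemize}
Written in terms of complementary slackness, Mader's min-max formula reads as follows.\footnote{The usual formulation \cite[Theorem 73.2]{schrijver} has no labels. To obtain them, label the terminals outside $X$ and the vertices with a neighbour in another part, using one colour for each component of the graph formed by the edges between distinct parts.}

\begin{thm}[Mader \cite{mader}]\label{finite}
If $G$ is finite, then some packing is tight for some barrier.
\end{thm}

The main result of this paper removes the finiteness assumption.

\begin{thm}\label{main}
In every graph with coloured terminals there is a packing $\cP$ that is tight for some barrier. Such a $\cP$ is \textbf{strongly maximal}: $|\cQ\setminus\cP|\le|\cP\setminus\cQ|$ for every packing $\cQ$.
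\end{thm}

\begin{cor}\label{edge}
For every graph $G$ and every $T\subseteq V(G)$ there is a strongly maximal system of edge-disjoint $T$-paths.
\end{cor}

For two colours, Theorem \ref{main} is the undirected Erd\H os--Menger conjecture, proved by Aharoni and Berger \cite{AB}. If all vertices are terminals of distinct colours, it is Aharoni's theorem on matchings in infinite graphs \cite{aharoni}. Corollary \ref{edge} was conjectured by Jo\'o in connection with his work on the Lov\'asz--Cherkassky theorem \cite{jooLC,jooLC2}. That work treats the inner Eulerian case, where Nash-Williams' theorem on partitions into cycles is available.

We cut the graph along a chain of elementary submodels, as Soukup \cite{soukup} and Jo\'o \cite{joo} did for Nash-Williams' theorem and its directed analogue. The new difficulty is that a path may be unable to end in the submodel in which it starts. We therefore let paths stop temporarily at artificial terminals. These are placed so that the resulting problem reduces to the Aharoni--Berger theorem, and so that every stopped path can be finished later.

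Waves, and the idea of growing a tree from a terminal until it is either linked or enclosed, are adapted from \cite{AB}. Our critical parts and auxiliary digraph are infinite versions of tools from the finite theory, see \cite{CCG,pap,SS}. Proposition \ref{test}(ii) is a form of the delta-matroid property of Mader packings, see \cite{wahlstrom}.

\section{Notation}

An \textbf{instance} is a graph with coloured terminals. Colours are taken from a fixed, sufficiently large set. A packing \textbf{covers} the ends of its paths, and it is \textbf{perfect} if it covers all terminals. A \textbf{modification} of a packing is a packing obtained by removing and adding \emph{finitely many} paths. A packing is \textbf{optimal} if no modification adds more paths than it removes.

We often attach auxiliary terminals of degree at most one that do not have to be covered. These are the \textbf{exits}, and a packing is \textbf{complete} if it covers all other terminals. Two colours are reserved for \textbf{blank} exits. Blank exits are always attached in pairs, one of each of these colours at the same vertex.

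If a packing is tight, a labelled vertex that is not an end of an assigned crossing is \textbf{spare}. We write $p_K$ for the spare vertex of a part $K$, if there is one. All labelled vertices on a path $P$ of the packing are spare, except the ends of the crossing assigned to $P$. We use the following consequence freely: $P$ contains no vertex of $X$ that is not assigned to it, and it contains at most one labelled vertex from each part other than the part of its crossing.

By a \textbf{model} we mean an infinite elementary submodel $M$ of a large enough fragment of the universe with $|M|\subseteq M$; see \cite{soukup}. Elements of $M$ of size at most $|M|$ are subsets of $M$. Hence each path of a packing in $M$ either lies in $M$ or avoids it.

A \textbf{linkage} in a digraph is a set of disjoint finite directed paths. Besides Theorem \ref{finite} we use two known results, for a digraph with a set $A$ of sources and a set $B$ of sinks.
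\begin{itemize}
\item (Aharoni--Berger \cite{AB}.) There are an $A$--$B$ linkage and an $A$--$B$ separator that consists of one vertex from each path of the linkage.
\item (Pym \cite{pym}, see also \cite{DT}.) For any two $A$--$B$ linkages there is a third one that covers the initial vertices of the first and the terminal vertices of the second.
\end{itemize}

\section{Waves and basic facts}

\begin{prop}\label{compact}
A packing is optimal if and only if it is tight for some barrier.
\end{prop}
\begin{proof}
Let $\cP$ be tight. Each path added in a modification needs a vertex of $X$ or a crossing. A part from which $k$ assigned crossings were removed has at most $2k+1$ labelled vertices available. Thus $\cP$ is optimal.

Let $\cP$ be optimal. Consider the finite sets $F\subseteq V(G)$ that contain each path of $\cP$ they meet. The paths inside $F$ form a maximum packing of $G[F]$, so by Theorem \ref{finite} and counting they are tight for a barrier of $G[F]$. Take an ultrafilter on these sets containing $\{F:v\in F\}$ for each vertex $v$. Let it decide membership in $X$, being labelled, lying in the same part, having the same colour, and which of its finitely many possible assignments a path receives. Each requirement concerns finitely many vertices and paths, so it is preserved.
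\end{proof}

A \textbf{wave} consists of a barrier with a distinguished, possibly empty part $R$, its \textbf{rest}, together with the following pairwise disjoint paths:
\begin{itemize}
\item good paths avoiding $R$, with an assignment that satisfies the tightness conditions for $X$ and for all parts other than $R$;
\item for each labelled $b\in R$ a \textbf{stub}, i.e., a path from a terminal to $b$ that contains no other terminal and meets $R$ only in $b$.
\end{itemize}
Terminals in $R$ have trivial stubs. All edges of a stub are neutral. A terminal lying on none of these paths is \textbf{uncovered} by the wave. The \textbf{quotient} is the instance $G[R]$ whose terminals are the labelled vertices of $R$.

We need three operations. First, we may \textbf{restrict} a wave to $G-N$ whenever $N$ contains each path and stub that it meets. Second, a wave can be \textbf{composed} with a wave of its quotient: replace $R$ by the new barrier, prolong the new paths and stubs by the old stubs, and discard the old stubs that are not used. Third, a chain of successive compositions has a \textbf{limit}. Its rest is the intersection of the rests, and its set $X$, its other parts and its good paths are all those that have appeared. The stub of a labelled vertex of this rest is eventually constant. Stubs that grow into rays are discarded.

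An instance is \textbf{loose} if the rest of every wave is the whole vertex set, and it is \textbf{unhindered} if no wave leaves a terminal uncovered. Loose instances are unhindered. By composing as long as possible, every wave extends to one with a loose quotient.

A packing $\cQ$ \textbf{runs along} a wave if it consists of the good paths of the wave and a packing of the quotient prolonged by stubs, and every nontrivial stub is used.

\begin{prop}\label{count}
Let $\cQ$ run along a wave with rest $R$. No modification of $\cQ$ gains more terminals outside $R$ than it loses. If it gains as many as it loses, then it runs along a wave with the same barrier and rest.
\end{prop}
\begin{proof}
Give weight $2$ to the vertices of $X$ and the crossings outside $R$, and weight $1$ to the labelled non-terminals of $R$. As in Proposition \ref{compact}, the weight available to the added paths is at most the number of terminals outside $R$ covered by the removed ones. An added path avoiding $R$ needs an object of weight $2$. For any other added path, the segment from an end outside $R$ to the first vertex in $R$ needs an object of its own. In case of equality, the paths avoiding $R$ use all available objects of weight $2$ and these segments use all those of weight $1$. The segments are then the required stubs.
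\end{proof}

\begin{prop}\label{test}
Let $\cQ$ be a packing and let $u$ be a terminal that it does not cover. Call the exits and the uncovered terminals other than $u$ optional. Say that $u$ can be added if some modification covers all non-optional terminals.
\begin{enumerate}
\item[(i)] If $u$ cannot be added, then $\cQ$ runs along a wave that leaves $u$ uncovered and has all optional terminals in its rest.
\item[(ii)] If $u$ can be added, then this can be done so that exactly one optional terminal changes between covered and uncovered.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Give each covered exit an optional twin with the same colour and neighbour. Add a large infinite clique $C$ of terminals of distinct new colours, joined to all optional terminals. Extend $\cQ$ by single edges meeting $C$ so that only $u$ and one $k\in C$ remain uncovered. This packing is optimal, hence tight. The vertices $u$ and $k$ are spare, so they lie in different parts. Let $R$ be the part of $k$.

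Paths whose assignment is not in $R$ avoid $R$, and each other path consists of a crossing in $R$ and two stubs. All neighbours of $k$ lie in $R\cup X$, so the added edges lie in $R$. Suppose that a covered exit lies in $X$. Its twin is in $R$, so its neighbour lies in $R\cup X$ or is labelled with the colour of the exit. None of this is possible on a good path to which the exit is assigned. Deleting $C$ and the twins gives the wave.

(ii) Suppose not. Add a terminal $d$ adjacent to all covered optional terminals. For each uncovered optional terminal $o$, add a terminal $o'$ adjacent to $o$ and $d$, and add the path $oo'$ to $\cQ$. Use distinct new colours. The packing obtained misses only $u$ and $d$ and is optimal. Take a barrier for which it is tight, and let $K$ be the part of $d$; then $u\notin K$.

Now add $u$ by a modification, removing the paths $oo'$ where necessary. The finitely many uncovered terminals lie in $K\cup X$. Cover each of them using a new pendant terminal of a new colour. Put the $m$ new terminals attached to $K$ into $K$, and make the others singleton parts. The number of paths has grown by at least $(m+2)/2$, whereas the barrier allows at most $\lfloor(m+1)/2\rfloor$.
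\end{proof}

Note that in (i) a vertex carrying blank exits belongs to $R\cup X$.

\begin{prop}\label{one}
If $G$ is loose, then deleting one terminal, or turning one non-terminal into a terminal, gives an unhindered instance.
\end{prop}
\begin{proof}
Let $y$ be this vertex, and suppose that a wave of the new instance leaves $u$ uncovered. If $y$ was made a terminal and is uncovered, then the wave is a wave of $G$, contradicting looseness. Otherwise attach a new terminal $y'$ to $y$ in $G$, as a singleton part. If $y$ was deleted, give $y'$ a new colour, put $y$ into $X$ and add the path $y'y$. If $y$ was made a terminal, give $y'$ its colour and prolong the path or stub at $y$ to $y'$.

Attach blank exits to all vertices of the rest and prolong the stubs to them. Remove the path of $y'$. Since $G$ is unhindered, Proposition \ref{test}(i) lets us add, without using $y'$, first the other end of that path (unless it is an exit) and then $u$. By Proposition \ref{count} we obtain a wave of $G$ whose rest misses $u$, a contradiction.
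\end{proof}

\subsection*{An auxiliary digraph}

Let $K\ne R$ be a part of a wave that has a spare vertex. Regard $G[K]$ as an instance whose terminals are its labelled vertices. The assigned crossings form a packing $\mathcal C_K$ that misses only $p_K$. We call $K$ \textbf{critical} if $\mathcal C_K$ has a perfect modification whenever a new pendant terminal is attached to a vertex of $K$ by a non-neutral edge. In this case:
\begin{itemize}
\item for each labelled $q\in K$, some modification of $\mathcal C_K$ is a perfect packing of $G[K]-q$;
\item each unlabelled $q\in K$ is \textbf{reachable} in at least two colours $c$. This means that a path from a labelled vertex of colour $c$ to $q$, with no other labelled vertex, together with a modification of $\mathcal C_K$ disjoint from it covers all labelled vertices of $K$.
\end{itemize}
A wave is critical if all its parts other than $R$ that have a spare vertex are critical.

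\begin{prop}\label{critical}
Every wave can be made critical without changing its paths, stubs or quotient.
\end{prop}
\begin{proof}
If a pendant terminal $z$ shows that $K$ is not critical, then $\mathcal C_K$ is optimal in $G[K]+z$. Replace $K$ by a barrier for which $\mathcal C_K$ is tight, omitting $z$. As $z$ and $p_K$ lie in different parts, this splits $K$, enlarges $X$ or labels a new vertex. Repeat transfinitely, taking common refinements at limits. The object assigned to a path only shrinks, so it is eventually constant and the limits are waves.
\end{proof}

Let $N\subseteq V(G)$ and let $\cW$ be a critical wave of $G-N$. The digraph $D(\cW)$ has three kinds of nodes:
\begin{itemize}
\item the labelled vertices, among which the terminals are the \textbf{sources};
\item a \textbf{port} $(y,c)$ for each $y\in X\cup N$ and each colour $c$, unless $y$ is a terminal of colour $c$;
\item a \textbf{sink} $s_q$ for each labelled $q$ that lies in $R$ or is not spare, one sink for each terminal in $X$, and two sinks for each non-terminal in $X$.
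\end{itemize}
Its arcs are the following, whenever both nodes exist:
\begin{itemize}
\item $q\to q'$ if $qq'$ is neutral and $q'$ is not a terminal;
\item $q\to s_q$, and $p_K\to s_q$ for $q\in K$;
\item $q\to(y,c)$ if $q$ has colour $c$ and is adjacent to $y$;
\item $p_K\to(y,c)$ if an unlabelled neighbour of $y$ in $K$ is reachable in colour $c$;
\item all arcs from the ports of an $x\in X$ to the sinks of $x$.
\end{itemize}
Follow each good path of $\cW$ from its ends to its assignment, and follow each stub. This gives a linkage $\cL(\cW)$ from some of the sources onto all sinks.

Conversely, a linkage onto all sinks can be \textbf{realised} by good paths and stubs in $G$. In a part $K$ we use $\mathcal C_K$, unless the linkage uses an arc $p_K\to s_q$ or an arc from $p_K$ through an unlabelled vertex. In these cases we use the corresponding modification given by criticality. Paths arriving at distinct ports of $x$ have distinct colours, and we join them at $x$. The same recipe applies to any single part or vertex of $X$ whose sinks are all used. Changing finitely many directed paths changes only finitely many paths of $G$.

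For a set $Z$ of nodes, let $\partial Z$ be the set of nodes outside $Z$ with an in-neighbour in $Z$.

\begin{prop}\label{convert}
Let $N=\emptyset$ and let $Z$ contain no sink. Suppose that $\cL$ links some sources onto $\partial Z$, and that all its other nodes lie in $Z$. Then $G$ has a wave with the following barrier.
\begin{itemize}
\item A part is kept if it has a spare vertex and all its labelled vertices are in $Z$.
\item An $x\in X$ is kept if it has at least as many ports in $Z\cup\partial Z$ as it has sinks.
\item All other vertices form the rest. Its labelled vertices are its terminals, its formerly labelled vertices in $Z\cup\partial Z$, and its vertices $x\in X$ with a port $(x,c)\in\partial Z$, which get colour $c$.
\end{itemize}
A source in $Z$ that is not used by $\cL$ is uncovered by this wave.
\end{prop}
\begin{proof}
By the definition of the arcs, every edge leaving a kept part is neutral or ends in a kept vertex of $X$. For an edge at an unlabelled vertex this holds because that vertex is reachable in two colours.

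Let $K$ be a part that is not kept. We claim that each labelled $q\in K\cap Z$ is followed in $\cL$ by a sink. If $p_K\in Z$, then all sinks of $K$ are in $\partial Z$, and some labelled $q_0\in K$ is outside $Z$. So $s_{q_0}$ is entered from $p_K$ and every other $s_q$ from $q$. Otherwise $s_q$ can only be entered from $q$.

If a port of $x$ lies in $Z$, then $\cL$ uses all sinks of $x$ and $x$ is kept. Otherwise its ports in $\partial Z$ are ends of paths of $\cL$. Discard surplus paths at the kept vertices of $X$, and realise the remaining ones in the kept parts and vertices. They give the required good paths and stubs.
\end{proof}

\begin{prop}\label{linking}
Let $G$ be unhindered and let $G^+$ arise from $G$ by attaching exits. If $G^+$ has a packing that is tight for a barrier in which each exit is a singleton part, then $G^+$ has a complete packing.
\end{prop}
\begin{proof}
Regard the packing as a wave $\cW$ with empty rest and make it critical. Apply the Aharoni--Berger theorem in $D(\cW)$ to the set $A$ of sources that are not exits and the set of sinks. Let $Z$ be the set of nodes reachable from $A$ without meeting the separator. The initial segments of the linkage satisfy the hypothesis of Proposition \ref{convert}, and all exits lie in the rest of the resulting wave. Deleting them gives a wave of $G$. Since $G$ is unhindered, the linkage covers $A$. By Pym's theorem, applied to this linkage and $\cL(\cW)$, some linkage covers both $A$ and all sinks. Realise it.
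\end{proof}

Return to a critical wave $\cW$ of $G-N$ with rest $R$. Let $Z(\cW)$ be the smallest set $Z$ of nodes with the following two properties.
\begin{itemize}
\item It contains the uncovered terminals, the labelled vertices of $R$, and all ports of vertices that have an unlabelled neighbour in $R$.
\item Let $z\to w$ be an arc with $z\in Z$. If $w$ lies on a path of $\cL(\cW)$, then all nodes before $w$ on this path are in $Z$. Otherwise $w\in Z$.
\end{itemize}
Then $Z$ contains all stubs and no sink, and it meets each path of $\cL(\cW)$ in an initial segment. For $y\in N$ let
\[ S_{\cW}(y):=\{c:(y,c)\in Z(\cW)\}. \]

\begin{prop}\label{supply}
Let $G'$ arise from $G$ as follows. Delete each terminal $y\in N$ with $S_\cW(y)\neq\emptyset$ and each non-terminal $y\in N$ with $|S_\cW(y)|\ge2$. Turn each non-terminal $y\in N$ with $S_\cW(y)=\{c\}$ into a terminal of colour $c$.
\begin{enumerate}
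\item[(i)] $G'$ has a wave whose quotient is the union of the quotient of $\cW$ and a disjoint instance $L$, with only neutral edges between the two. The undeleted vertices of $N$ are in $L$, and $L-N$ has a perfect packing.
\item[(ii)] Suppose that an arc from $Z(\cW)$ enters $(y,c)$, where $y\in N$. By changing finitely many paths and stubs we can obtain in addition a path from a terminal of colour $c$ to $y$, which enters $y$ from the part containing the tail of the arc. All previously covered terminals stay on paths, and each terminal of $L-N$ is still reached from outside $L$ in its own colour. On $R$ there is at most one change: either one labelled vertex loses its stub (and may be used by the new paths), or one new path runs from a terminal to an unlabelled vertex.
\item[(iii)] Let $M$ be a model containing $G$ and $\cW$ with $N\subseteq M$. Let $\cW'$ be the restriction of $\cW$ to $G-M$ composed with a critical wave. Then each node of $Z(\cW')$ that is a labelled vertex outside $R$, or a port of $X\cup N$, belongs to $Z(\cW)$.
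\end{enumerate}
\end{prop}
\begin{proof}
(i) Apply Proposition \ref{convert} in $G-N$ to $Z=Z(\cW)$ and the initial segments of $\cL(\cW)$. Then add the undeleted vertices of $N$ to the rest. The conditions on the edges at $N$ and at $R$ follow from the definitions of $Z$ and $G'$. A good path of $\cW$ whose assignment is not kept consists of two stubs of the new wave and a good path of $L-N$. These middle segments cover all terminals of $L-N$.

(ii) Add an auxiliary source with an arc to $s_b$ for each labelled $b\in R$. Add one with an arc to $(x,c')$ for each port of an $x\in X$ that has an unlabelled neighbour in $R$. By the definition of $Z$, an $\cL(\cW)$-alternating trail leads from an unused source to the given arc, within $Z\cup\partial Z$. Switch along it and realise the result. All sinks remain used, and the paths are unchanged from $\partial Z$ onwards.

If the trail starts at an uncovered terminal, nothing changes on $R$. If it starts with the arc to $s_b$, then $b$ loses its stub. If it starts with an arc to a port of $x$, then $x$ is joined to just one terminal, and we prolong this path to an unlabelled vertex of $R$.

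(iii) A part that meets $M$ has its spare vertex in $M$, so the restriction is critical and has no new arcs between old nodes. Consider the nodes of $D(\cW')$ that are in $Z(\cW)$, are vertices or ports of vertices of $R$, or are ports of $M\setminus N$. We check that this set has the two defining properties of $Z(\cW')$.

An arc from a vertex of $R$ to an old node outside $R$ is either an old arc from a labelled vertex of $R$, or ends at a port of a vertex with an unlabelled neighbour in $R$. Every new or discarded path, and every path leading to $R$, runs outside $R$ only along old stubs, and these lie in $Z(\cW)$. In particular, the newly uncovered terminals outside $R$ lie in $Z(\cW)$. Both properties follow.
\end{proof}

\subsection*{Finishing a prescribed path}

\begin{lem}\label{finish}
Let $G$ be an instance with exits, let $a$ be a terminal that is neither an exit nor adjacent to one, and let $\cS$ be a complete packing of $G-a$. Then at least one of the following holds.
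\begin{enumerate}
\item[(i)] $\cS$ has a complete modification in $G$ in which the path of $a$ does not end at a blank exit.
\item[(ii)] The instance $G$ without its exits has a wave that leaves $a$ uncovered.
\end{enumerate}
\end{lem}
\begin{proof}
Assume that (i) fails, and let $j$ be the colour of $a$. We maintain a set $T\ni a$, an instance $H$ with exits that is disjoint from $T$, and a complete packing $\cS$ of $H$. Exits may be added and deleted along the way. The vertices of $T-a$ are non-terminals of $G$, but we regard all of $T$ as terminals of colour $j$. Let $H+T$ consist of $H$, $T$ and the edges of $G$ between them.

A \textbf{link} is a modification of $\cS$ in $H+T$ that covers all non-exit terminals of $H$, and in which one or two paths meet $T$, none of them ending at a blank exit. We keep two invariants.
\begin{enumerate}
\item[(a)] There is no link.
\item[(b)] If we ignore the exits and the edges between $T$ and $H$, then $H$ is the quotient of a wave that leaves all of $T$ uncovered.
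\end{enumerate}
We start with $T=\{a\}$ and $H=G-a$. If we reach a position in which all neighbours of $T$ in $H$ are terminals of colour $j$, then the ignored edges are neutral and (ii) follows.

\emph{Moves.} A path $Q$ starting at $t\in T$ is \textbf{available} if it is trivial, or if it ends at a blank exit and is the only path meeting $T$ in some modification of $\cS$ that covers all non-exit terminals of $H$. A move is determined by an available $Q$ and a non-exit vertex $y$ on it.

First add the non-exit vertices of $Q$ to $T$, and delete them and their exits from $H$. Call the results $T'$ and $H'$. Let $\cS'$ be the modification without $Q$, or $\cS$ if $Q$ is trivial. There is still no link. Indeed, if the only path of a link meeting $T'$ ends on $Q-t$, prolong it along $Q$ to $t$. If both paths end on $Q-t$, prolong the earlier to $t$ and the later to the blank exit. If exactly one of two paths ends there, prolong it to the blank exit. Each case gives a link in the previous position.

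Let $Y$ be the set of non-exit vertices of $Q$ after $y$. Form $J$ from $H'+T'$ by deleting $Y$ and attaching temporary blank exits to its neighbours in $H'$. Call an edge $yz$ \textbf{live} if $y$ can be added to $\cS'$ in $J$ using this edge.

For a live edge $yz$, choose the modification as in Proposition \ref{test}(ii). If a second path meets $T'$, then no temporary exit is used. Both paths end at blank exits, since there is no link, and we remove the second. Otherwise at most one temporary exit is used. Replace it by a final segment of $Q$ and prepend $Q[t,y]$ to the path of $y$; by (a) this path ends at a blank exit. In either case
\begin{equation}\label{live}
Q[t,y]+yz\text{ extends to an available path of the previous position.}
\end{equation}

Delete the live edges from $J$. By Proposition \ref{test}(i), $\cS'$ runs along a wave that leaves $y$ uncovered, and whose rest contains the exits and $T'\setminus(Y+y)$. The other end $z$ of a live edge lies in this rest. To see this, remove the path of $y$ from the modification above. By Proposition \ref{count} the remaining paths occupy $X$ and all labelled non-terminals of the rest, so the path from $z$ to a blank exit never leaves the rest. The neighbours of $Y$ lie in the rest or in $X$.

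We may therefore compose this wave with the one in (b), merging the two parts that contain $y$. The vertex $y$ is spare in both. The other vertices of $Q-t$ become singleton parts. Replace $H'$ by the quotient without $T'$ and the temporary exits, and replace $\cS'$ by its packing in the quotient. A link would lift to a link before taking the quotient, so (a) and (b) hold again.

\emph{Opening a vertex.} To \textbf{open} a non-terminal $w$ of $H$, attach blank exits to $w$ and to all its non-exit neighbours in $H$. To open a terminal $w$, attach blank exits to $w$ and an exit of the colour of $w$ to each such neighbour.

Suppose that opening $w$ would create a link $\cQ$. We claim that, instead, some move removes $w$ from $H$ or changes it from a non-terminal to a terminal. Let $P\in\cQ$ start at $t\in T$. Choose the last non-exit vertex $y$ of $P$ for which $P[t,y]$ extends to an available path $Q$, and make the move $(Q,y)$. Suppose that $w$ survives unchanged, and let $z$ follow $y$ on $P$.

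By (a), $z$ is not an old exit. If $z$ is a new exit, then $w$ is a terminal neighbour of $y$ whose colour is not $j$. The edge $yw$ is not live, so $w$ was removed by the move, a contradiction. Thus $z$ is not an exit. The choice of $y$ and \eqref{live} show that $z\notin Y$ and that $yz$ is not live.

Add to the rest of the wave found in the move the vertices of $Y$ as non-terminals, their exits, and the exits used to open $w$. It is still a wave, because $w$ lies in the rest and is labelled only if it was a terminal. Now $\cQ$, with $P$ shortened to start at $y$, contradicts Proposition \ref{count}.

\emph{The recursion.} Call a vertex \textbf{touched} once it has been on a path removed or added in a modification of $\cS$. We work in blocks of $\omega$ steps. A block begins with an edge $tw$, where $t\in T$ and $w\in H$ is not a terminal of colour $j$. If $tw$ is live for the trivial path at $t$, make a move with an available path through $w$. Otherwise make the trivial move at $t$. Either way $w$ leaves $H$ or becomes a terminal of colour $j$.

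During the block, open every touched vertex of $H$ if this preserves (a), and otherwise make the move from the claim. A touched vertex that becomes a terminal is treated again. Each step touches finitely many vertices, so at every limit all touched vertices remaining in $H$ are open. At a limit we take the limit wave. The packing consists of what remains of the paths that were never modified, together with an edge to a blank exit at each touched terminal.

It remains to check (a) at a limit. Suppose there is a link, and let $W$ be the finite set of non-exit vertices of $H$ on its added paths. Choose an earlier stage at which the exits and vertices of $T$ on these paths are present, the vertices of $W$ have their final status, the touched ones among them are open, and the never modified paths meeting $W$ have their final form.

At that stage, remove the paths meeting $W$ and insert the added paths of the link. If a non-exit terminal outside $W$ becomes uncovered, follow its former path to the first vertex $w\in W$. This vertex is open, so the preceding vertex has a suitable exit, at which we end the path. We obtain a link at the earlier stage, a contradiction.

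Each block removes a vertex from $H$ or turns one into a terminal, so the recursion terminates.
\end{proof}

\section{Proof of the main result}

\begin{lem}\label{mainlemma}
Every loose instance has a perfect packing.
\end{lem}

Let us first deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Take a wave with a loose quotient. A perfect packing of the quotient is tight for the barrier with a single part, so it is a wave with empty rest. The composition gives a tight packing $\cP$. If $\cP\setminus\cQ$ is finite, then $|\cQ\setminus\cP|\le|\cP\setminus\cQ|$ by optimality. If it is infinite, the inequality holds because every path of $\cQ\setminus\cP$ meets one of the finite paths of $\cP\setminus\cQ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{edge}]
Delete the loops and set aside the edges inside $T$ as paths of length one. Form an instance on the remaining edges, two of them being adjacent if they share an end outside $T$. An edge at $t\in T$ is a terminal of colour $t$. Every $T$-path gives a good path, and every good path contains the edge set of a $T$-path. Take an optimal packing and extract a $T$-path from each member. A finite improvement of the resulting system would improve the packing, and strong maximality follows as above.
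\end{proof}

We prove Lemma \ref{mainlemma} by induction on $\kappa=|V(G)|$. The deduction of Theorem \ref{main} does not increase cardinalities, so we may use it for instances smaller than $\kappa$.

\subsection*{The countable case}

Say that $G$ \textbf{reduces} to an instance $G'$ on an induced subgraph if there are disjoint paths that contain all terminals of $G$ and are of the following two kinds: good paths avoiding $G'$, and for each terminal $b$ of $G'$ one path from a terminal of the colour of $b$ that contains no other terminal and meets $G'$ only in its end $b$. No barrier is required. Reductions can be composed, and every unhindered instance reduces to a loose one.

\begin{claim}\label{countable}
If $G$ is countable and loose and $a$ is a terminal, then $G$ reduces to a loose instance in such a way that $a$ lies on one of the good paths.
\end{claim}

This proves the countable case. Enumerate the terminals, and whenever the next one is not yet on a good path, apply the claim to the end of its path in the current instance.

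\begin{proof}
Suppose not, and let $j$ be the colour of $a$. We construct finite connected sets $T_n$ whose only terminal is $a$, and critical waves $\cW_n$ of $G-T_n$ that have loose quotients $G_n$ and no uncovered terminals. Proposition \ref{one} gives $\cW_0$ for $T_0=\{a\}$.

Let $y$ be the first neighbour of $T_n$ in $G_n$, in a fixed enumeration of $V(G)$, that is not a terminal of colour $j$ in $G_n$. If $y$ is a terminal of $G_n$, join it to $a$ through $T_n$; the claim then holds by Proposition \ref{one}. Otherwise make $y$ a terminal of colour $j$ and take a wave with a loose quotient. It leaves no terminal uncovered. If $y$ is on a good path, prolong this path to $a$ and again the claim holds.

Thus $y$ is on a stub. Add the stub to $T_n$ and delete it from the wave. This deletes one terminal of a loose quotient, so Propositions \ref{one} and \ref{critical} give $\cW_{n+1}$.

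Let $T=\bigcup_nT_n$, and let $\cW$ be the limit wave of $G-T$ (the last wave, if the process stops). All neighbours of $T$ in its rest are labelled $j$. We apply Proposition \ref{supply} with $N=T$.

We first observe that a change given by Proposition \ref{supply}(ii) can also be made in $\cW_n$ for all large $n$. The uncovered terminals of $\cW$ are those whose stubs grew into rays, and these rays lie in $Z(\cW)$. If the alternating trail meets the rays, start it at its last node on one of them and use the initial segment of that ray. For large $n$ all other paths involved have their final form. The change then affects $G_n$ only by deleting one terminal or by creating one. By Proposition \ref{one} the resulting instance reduces to a loose one.

It follows that $S_\cW(t)\subseteq\{j\}$ for all $t\in T$, since a path of another colour could be prolonged through $T$ to $a$. Let $T'$ be the set of those $t$ with $S_\cW(t)=\{j\}$, and let $L\supseteq T$ be as in Proposition \ref{supply}(i). In $L$, turn the vertices of $T'$ back into non-terminals and attach an exit of colour $j$ to each. Consider the perfect packing of $L-T$.

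If $a$ can be added to it, then by Proposition \ref{test}(ii) this can be done with a single exit. Replace that exit by a path from Proposition \ref{supply}(ii). Only finitely many paths change, so by the observation the claim holds.

Otherwise the packing runs along a wave that leaves $a$ uncovered and has the exits in its rest. The packing avoids $T$, so $T$ contains no vertex of $X$ and no labelled non-terminal of the rest. Since $T$ is connected and contains $a$, it avoids the rest. Hence every vertex of $T'$ is labelled $j$, and deleting the exits gives a wave of $L$. Add the quotient of $\cW$ to its rest and compose it with the wave of Proposition \ref{supply}(i). The vertices of $T'$ lie on no path, so this is a wave of $G$ that leaves $a$ uncovered. This contradicts looseness.
\end{proof}

\subsection*{The uncountable case}

Let $\kappa>\aleph_0$. The induction hypothesis enters through the following claim, in which $H$ may have any size.

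\begin{claim}\label{small}
Let $\aleph_0\le\mu<\kappa$ and $|N|\le\mu$. If $\cP$ is an optimal packing of $H-N$, then $H$ has an optimal packing that differs from $\cP$ in at most $\mu$ paths.
\end{claim}
\begin{proof}
Take a model $M$ of size $\mu$ containing $H$, $N$ and $\cP$. A \textbf{patch} consists of a finite set $O\subseteq V(H)\setminus M$ that contains each path of $\cP$ it meets, and finitely many edges from $O$ to $O\cup M$, including the edges of these paths. Two patches are similar if they are isomorphic by a map that fixes the vertices and colours in $M$, preserves the terminals and the paths of $\cP$, and renames the other colours bijectively.

There are at most $\mu$ similarity classes. Each has more than $\mu$ members that pairwise share no vertex or colour outside $M$. Indeed, its description belongs to $M$, so $M$ contains a maximal family of copies that are disjoint outside the finitely many fixed vertices and colours. This family cannot be a subset of $M$. Choose infinitely many patches from each class, $\mu$ at most in total, pairwise sharing no vertex or colour outside $M$. Let $H'$ be their union with $H[V(H)\cap M]$.

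By induction $H'$ has an optimal packing $\cQ'$. Call a chosen patch idle if $\cQ'$ uses none of its edges to $M$. All but finitely many chosen patches in each class are idle. On an idle patch both $\cQ'$ and $\cP$ are maximum packings, so we may assume that they agree there. Let $\cQ$ consist of $\cQ'$ and the paths of $\cP$ outside $H'$.

Suppose that a modification $\cQ''$ improves $\cQ$. Form a patch $O$ that contains all vertices outside $M$ on the changed paths and each chosen patch that it meets, with the edges of $\cQ''$ and $\cP$ at $O$. Take a similar idle patch $O'$ disjoint from $O$. Move the portions of $\cQ''$ in $O$ to $O'$, in place of the paths of $\cP$ there, and restore $\cP$ on $O$. All paths remain good by our choice of colours, and their number is unchanged. The result agrees with $\cP$ outside $H'$, so it improves $\cQ'$, a contradiction.
\end{proof}

\begin{claim}\label{few}
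Let $H$ be unhindered, $\aleph_0\le\mu<\kappa$ and $|N|\le\mu$. Every wave of $H-N$ leaves at most $\mu$ terminals uncovered.
\end{claim}
\begin{proof}
Suppose not. Add a clique $C$ of more than $|V(H)|+\mu$ terminals of distinct new colours, joined to the rest of the wave. Prolong the stubs into $C$ and match the remainder of $C$. This packing is tight in the enlarged instance minus $N$. By Claim \ref{small} the enlarged instance has an optimal packing that misses two terminals of $H$ and contains infinitely many edges of $C$.

Replace the ends in $C$ of the paths meeting $H$ by blank exits. Since $H$ is unhindered, both terminals can be added. Now return from the exits to $C$, rematching finitely many of its vertices. At most one vertex of $C$ is lost, which contradicts optimality.
\end{proof}

Let $H$ be loose and let $\mu<\kappa$ be infinite. A \textbf{state} is a pair $(M,\cW)$, where $M\ni H$ is a model of size $\mu$ and $\cW$ is a critical wave of $H-M$. To \textbf{extend} it, we may restrict $\cW$ to $H-M'$ for a model $M'\ni M,\cW$ of size $\mu$, and we may compose it with a critical wave. Chains of fewer than $\mu^+$ extensions have limits.

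By Proposition \ref{supply}(iii), the number $\min\{2,|S_\cW(y)|\}$ never increases under extension. Call a state \textbf{saturated} if no extension decreases it for any $y\in V(H)\cap M$. Every state has a saturated extension with a loose quotient. To find one, minimise the number successively for all vertices of the current model, repeat this $\omega$ times, and finally compose until the quotient is loose.

Let $G$ be loose with $V(G)=\{v_\xi:\xi<\kappa\}$, and put $\mu_\xi=|\xi|+\aleph_0$. We define decreasing loose instances $G_\xi$, starting with $G_0=G$, and attach exits to $G$ along the way.

At step $\xi$ choose a saturated state for $G_\xi$ and $\mu_\xi$ whose model contains $v_\xi$ and whose wave $\cW_\xi$ has a loose quotient. This quotient is $G_{\xi+1}$. Let $N_\xi$ be the set of vertices of $G_\xi$ in the model. To each $y\in N_\xi$ attach
\begin{itemize}
\item a pair of blank exits if $|S_{\cW_\xi}(y)|\ge2$;
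\item one exit of colour $c$ if $S_{\cW_\xi}(y)=\{c\}$.
\end{itemize}
The instance $G_\xi$ with these exits has a wave with quotient $G_{\xi+1}$ in which the exits are singleton parts. Indeed, start with the wave of Proposition \ref{supply}(i). By Claim \ref{small} its instance $L$ has a tight packing, so we may remove $L$ from the rest. Put each deleted vertex into $X$, on a path formed with its exits. If a vertex was made a terminal and is covered, prolong its path to its exit.

At a limit step take the limit of these waves, and compose further until the quotient is loose.

Let $G^+$ be $G$ with all the exits, and let $G_\eta^+$ be $G_\eta$ with the exits attached at steps $\xi\ge\eta$. The composition of all waves from step $\eta$ onwards has empty rest. Hence Proposition \ref{linking} gives
\[ \text{a complete packing $\cS_\eta$ of $G_\eta^+$ for every $\eta<\kappa$.} \]
From now on all models contain this entire construction. It remains to get rid of the exits.

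\begin{claim}\label{service}
Let $y\in N_\eta$ carry an exit, and let $i$ be a non-blank colour different from the colour of this exit. Let $M\ni\eta$ be a model of size $\mu_\eta$. Add $y$ to $G^+-M$ as a terminal of colour $i$. The resulting instance has a complete packing in which the path of $y$ does not end at a blank exit. If the exit at $y$ is not blank, then this path ends at a terminal of $G$.
\end{claim}

We show first that Claim \ref{service} completes the proof of Lemma \ref{mainlemma}. Take a continuous chain $\langle M_\alpha:\alpha<\kappa\rangle$ of models with $|M_\alpha|=\mu_\alpha$, $\alpha\subseteq M_\alpha$ and $M_\alpha\in M_{\alpha+1}$. Choose an injection $\tau:\bigcup_\eta N_\eta\to\kappa$ such that
\[ \tau(y)>\eta\quad\text{and}\quad\mu_{\tau(y)}=\mu_\eta\qquad(y\in N_\eta). \]
This can be done recursively, since at most $\mu_\eta$ vertices are treated up to step $\eta$.

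Start with the paths of $\cS_0$ that lie in $M_0$. At step $\alpha$ suppose that $\alpha=\tau(y)$ and that one of our paths runs from a terminal of $G$, of colour $i$, to an exit at $y$. Choose a packing as in Claim \ref{service} for $M=M_\alpha$, as an element of $M_{\alpha+1}$. Add those of its paths that lie in $M_{\alpha+1}$, using the path of $y$ in place of the exit. In all other cases add the paths of $\cS_0$ that lie in $M_{\alpha+1}\setminus M_\alpha$. Paths joining two exits are always discarded.

The paths stay disjoint, and each terminal of $G$ is eventually covered. An exit first used at step $\alpha$ lies outside $M_\alpha$. So it was attached at a step $\eta\ge\alpha$, and it will be replaced at a step later than $\alpha$. A blank exit is replaced by a terminal of $G$ or a non-blank exit, and a non-blank exit by a terminal of $G$. Thus each path is prolonged at most twice, and we end with a perfect packing of $G$.

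\begin{proof}[Proof of Claim \ref{service}]
Let $\cV$ be the composed wave leading from $G$ to $G_\eta$. The exits of the earlier steps, and the paths of $\cV$ containing them, lie in $M$. By Claim \ref{few}, so do the terminals left uncovered by $\cV$ or by $\cW_\eta$. It is therefore enough to find the packing in $G_\eta^+-M$ together with $y$, because we can then add the good paths and stubs of $\cV$ outside $M$.

Restrict $\cW_\eta$ to $G_\eta-M$. It leaves no terminal uncovered. Its quotient, with its exits, has the complete packing formed by the paths of $\cS_{\eta+1}$ outside $M$.

Suppose that a new pendant terminal, attached to a non-exit vertex of the quotient by a non-neutral edge, cannot be added to this packing. By Proposition \ref{test}(i) the packing runs along a wave with the exits in its rest. As the edge is not neutral, this wave removes from the rest some vertex other than the new terminal. Delete the new terminal, pass to the quotient, and repeat as long as possible. All these waves run along the same packing, so no stub grows into a ray.

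We obtain a critical extension $\cW^1$ without uncovered terminals. Let $R_1$ be its rest, and let $\cS$ be the complete packing of its quotient with the exits. By construction,
\begin{equation}\label{flex}
\begin{gathered}
\text{this quotient still has a complete packing after deleting one terminal}\\
\text{or after turning one non-terminal into a terminal.}
\end{gathered}
\end{equation}

Suppose that an arc from $Z(\cW^1)$ enters a port $(y,c)$ with $c\neq i$. Then Proposition \ref{supply}(ii) and \eqref{flex} give the desired packing, and the path of $y$ ends at a terminal of $G$. So assume that there is no such arc.

By saturation, $S_{\cW^1}(y)$ contains a colour other than $i$. Hence $y$ has an unlabelled neighbour in $R_1$, and the exits at $y$ are blank. Apply Lemma \ref{finish} to $\cS$ and to the quotient together with the terminal $y$ and its edges to $R_1$. In case (i) we are done, after lifting the packing along $\cW^1$.

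In case (ii), delete $y$ from the wave obtained, make the wave critical, and compose $\cW^1$ with it. This gives an extension $\cW^2$ in whose rest $y$ has no unlabelled neighbour. By saturation, some arc from a node $z\in Z(\cW^2)$ enters a port $(y,c)$ with $c\ne i$. If $z\notin R_1$, then $z\in Z(\cW^1)$ by Proposition \ref{supply}(iii), whose proof also applies when nothing is deleted. This contradicts our assumption. So $z\in R_1$.

Consider $G_\eta-M$ together with $y$ and only its edges to $R_1$. The wave from Lemma \ref{finish}, composed with $\cW^1$, is a wave of this instance. It has the paths and stubs of $\cW^2$ and leaves $y$ uncovered. Attach blank exits to all vertices of its rest and prolong the stubs to them. Proposition \ref{supply}(ii) now gives a modification that covers $y$ and loses no terminal outside the rest. This contradicts Proposition \ref{count}.
\end{proof}

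This completes the proof of Lemma \ref{mainlemma}, and with it the proof of Theorem \ref{main}.

\end{document}
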